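\documentclass[a4paper,11pt]{article}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{problem}{Problem}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}

\newcommand{\eps}{\varepsilon}
\newcommand{\PI}[1]{\Pi_{\infty}^{(#1)}}

\title{On the semiring structure and the gaps of the set of Tur\'an densities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that for every $r$ the Tur\'an densities of families of $r$-graphs are closed under the operation $\alpha+\beta-\alpha\beta$, and hence form a commutative semiring. This solves a problem of Grosu.

The reason is topological. We show that for every $r \geq 3$, all numbers between $\frac{16}{9}\frac{r!}{r^r}$ and $1$ are Tur\'an densities. For $3$-graphs this is the interval $[32/81,1]$, which extends below the value $4/9$ at which the method of Frankl and R\"odl stops. By a theorem of Baber and Talbot, $16/9$ cannot be replaced by a constant smaller than $4/3$.
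\end{abstract}

\tableofcontents

\section{\normalsize Introduction}

For a family $\mathcal{F}$ of $r$-graphs, write $\mathrm{ex}(n,\mathcal{F})$ for the largest size of an $n$-vertex $r$-graph containing no member of $\mathcal{F}$. The limit $\pi(\mathcal{F})$ of $\mathrm{ex}(n,\mathcal{F})/\binom{n}{r}$ is the \textit{Tur\'an density} of $\mathcal{F}$. We study the set $\PI{r}$ of these limits, where $\mathcal{F}$ may be infinite. A number $\alpha \in [0,1)$ is a \textit{jump} for $r$-graphs if $\PI{r}$ misses some interval $(\alpha,\alpha+\eps)$.

The set $\PI{2}$ consists of $1$ and the numbers $1-1/k$, $k \geq 1$, so it inherits an addition and a multiplication from the positive integers. Grosu \cite{Grosu} asked whether this structure survives for hypergraphs. Put $\mathfrak{h}(\alpha) = (1-\alpha)^{-1/(r-1)} \in [1,\infty]$ and define two operations on $[0,1]$ by
\begin{equation}
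\label{eq:ops}
\mathfrak{h}(\alpha \oplus_r \beta) = \mathfrak{h}(\alpha)+\mathfrak{h}(\beta), \qquad \mathfrak{h}(\alpha \otimes \beta) = \mathfrak{h}(\alpha)\mathfrak{h}(\beta).
\end{equation}
Thus $\alpha \otimes \beta = \alpha+\beta-\alpha\beta$ for every $r$. Grosu proved that $\PI{r}$ is closed under $\oplus_r$. He also showed that the natural product of hypergraphs fails to realise $\otimes$, and he left closure under $\otimes$ open \cite[Problem 4]{Grosu}. We settle this problem.

\begin{theorem}
\label{thm:semiring}
$(\PI{r}, \oplus_r, \otimes)$ is a commutative semiring for every $r \geq 2$.
\end{theorem}

Our proof goes through the problem of Erd\H os of locating the jumps, so let us recall some of its history.

Erd\H os \cite{Erdos} showed that $\PI{r} \cap (0, r!/r^r) = \emptyset$. Baber and Talbot \cite{BT} found two more gaps in $\PI{3}$, the higher of which contains $(0.2871, 8/27)$. In the other direction, Frankl and R\"odl \cite{FR} constructed the first non-jumps. For $3$-graphs their method later gave the non-jumps $5/9$ \cite{FPRT}, $12/25$ \cite{YP}, $0.4552\ldots$ \cite{Shaw} and $4/9$ \cite{LM}. Liu and Mubayi \cite{LM} explained why $4/9$ is a barrier for the method, and conjectured that the jumps for $3$-graphs are exactly the numbers below $4/9$.

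Liu and Pikhurko \cite{LP} proved that $\PI{r}$ contains an interval $[1-\delta_r,1]$ for every $r \geq 3$, with $\delta_r$ very small. Much more is known when $r$ is large. Gu showed that $r!/r^r$ is a non-jump for $r \geq 5$ (see Gillott and Shaw \cite{GS}, who deduce further intervals from this). Li, Liu and Mubayi \cite{LLM} proved that $\PI{r} = \{0\} \cup [r!/r^r,1]$ for all large $r$, and the range $r \geq 18$ is reported in \cite{LL}. This gives Theorem~\ref{thm:semiring} for large $r$. For $r=3$ the same description is false, because of the gaps mentioned above.

Our main result holds in every uniformity.

\begin{theorem}
\label{thm:interval}
For every $r \geq 3$ we have
\begin{equation*}
\left[\frac{16}{9}\cdot\frac{r!}{r^r},\, 1\right] \subseteq \PI{r}.
\end{equation*}
In particular, every number in $[32/81,1]$ is the Tur\'an density of a family of $3$-graphs.
\end{theorem}

Hence the last gap of $\PI{3}$ ends between $8/27 = 0.296\ldots$ and $32/81 = 0.395\ldots$, and not at $4/9$. The lower bound also shows that $16/9$ cannot be replaced by a constant smaller than $4/3$. We do not determine the best constant, and we do not decide whether $2/9$ is a jump. The value $32/81 = \frac{2}{9} \otimes \frac{2}{9}$ is exactly what Theorem~\ref{thm:semiring} requires.

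\begin{proof}[Proof of Theorem \ref{thm:semiring}]
By \eqref{eq:ops} both operations are commutative and associative, and $\otimes$ distributes over $\oplus_r$. Closure under $\oplus_r$ is the theorem of Grosu, and closure under $\otimes$ is clear for $r=2$.

Let $r \geq 3$ and $\alpha, \beta \in \PI{r}$. Since $0$ is the unit of $\otimes$, we may suppose that $\alpha,\beta > 0$. Then both are at least $m := r!/r^r$, and $m \leq 2/9$. So $\alpha \otimes \beta \geq m(2-m) \geq \frac{16}{9}m$, and Theorem~\ref{thm:interval} applies.
\end{proof}

In particular the polynomial $2x-x^2$ maps $\PI{r}$ into itself for every $r$, as asked for in \cite[Problem 2]{Grosu}. The next consequence answers \cite[Problem 1]{Grosu} in a strong form.

\begin{corollary}
\label{cor:nested}
We have $\PI{2} \subsetneq \PI{3} \subsetneq \PI{4} \subsetneq \cdots$, and the union of these sets is $[0,1]$.
\end{corollary}
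\begin{proof}
Passing from $r$ to $r+1$ multiplies $r!/r^r$ by $(\frac{r}{r+1})^r \leq \frac{4}{9}$. So the interval given by Theorem~\ref{thm:interval} for $r+1$ properly contains $[r!/r^r,1]$. Finally, $r!/r^r \rightarrow 0$.
\end{proof}

Let us describe the proof of Theorem~\ref{thm:interval}. We build $3$-graphs from many parts, and inside each part we place a $3$-graph whose density is chosen from a finite list. These choices act as the digits of a numeral system. If the effect of raising one digit never exceeds the total range of the less significant ones, then the resulting densities fill an interval. Arguments of this kind are classical, as in Hall's theorem on sums of continued fractions \cite{Hall}. Liu and Pikhurko \cite{LP} also use one, inside a recursive construction in the sense of Pikhurko \cite{Pikhurko}, with digits of Frankl--R\"odl type.

The difficulty is that an optimal weighting of a recursive construction may skip levels and move to whichever deep level is densest. Then the deep digits are no longer insignificant. We prevent this by arranging the parts in a chain in which each part is tied to the next one. Every optimal weighting then decays geometrically along the chain, whatever the digits are. No sparse hypergraphs, designs or expanders are needed.

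Here is the plan of the paper. Section 2 fixes notation and lists the results we quote. Section 3 turns the problem into one about polynomials. Section 4, which is the core of the paper, shows that $[32/81, 0.41] \subseteq \PI{3}$. Section 5 deduces Theorem~\ref{thm:interval}, and Section 6 states some open problems.

\section{\normalsize Notation}

We write $\Delta_m$ for the set of non-negative vectors in $\mathbb{R}^m$ with sum $1$. For a polynomial $Q$ in $m$ variables we let $\lambda(Q)$ be its maximum on $\Delta_m$, and we call a vector attaining it \textit{optimal}. The \textit{Lagrangian} of an $r$-graph $G$ is $\lambda(G) := \lambda(p_G)$, where
\begin{equation*}
p_G(\mathbf{x}) := r!\sum_{e \in E(G)} \prod_{v \in e} x_v.
\end{equation*}

We shall use the following two known results.

\begin{theorem}[Brown--Simonovits \cite{BS}, Pikhurko \cite{Pikhurko}]
\label{thm:closure}
For every $r \geq 2$, the set $\PI{r}$ is the closure of the set of Lagrangians of $r$-graphs.
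\end{theorem}

Let $K_4^- = \{123,124,134\}$ and $F_{3,2} = \{123,124,125,345\}$.

\begin{theorem}[Frankl--F\"uredi \cite{FF}, Baber--Talbot \cite{BT}, Falgas-Ravry--Vaughan \cite{FRV}]
\label{thm:known}
We have $2/7 \leq \pi(K_4^-) \leq 0.2871$ and $\pi(\{K_4^-, F_{3,2}\}) = 5/18$.
\end{theorem}

The upper bounds in Theorem~\ref{thm:known} were proved with flag algebras. All other numerical statements below can be checked on a pocket calculator.

\section{\normalsize The Substitution Principle}

\begin{definition}
Let $r \geq 2$. A term is \emph{$r$-admissible} if it has one of the forms
\begin{equation*}
r!\,x_{j_1} \cdots x_{j_r} \qquad \textrm{or} \qquad d\,\frac{r!}{s!}\,x_i^s\,x_{j_1} \cdots x_{j_{r-s}},
\end{equation*}
where the indices are distinct, $2 \leq s \leq r$ and $d \in \PI{s}$.
\end{definition}

The next lemma is a variant of the pattern constructions in \cite{Pikhurko} and \cite{Grosu}.

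\begin{lemma}[The Substitution Principle]
If $Q$ is a sum of $r$-admissible terms with pairwise different monomials, then $\lambda(Q) \in \PI{r}$.
\end{lemma}
\begin{proof}
The value $\lambda(Q)$ is continuous in the coefficients of $Q$. By Theorem~\ref{thm:closure} we may therefore assume that in each term $\tau$ of the second form, $d = \lambda(G_\tau)$ for an $s$-graph $G_\tau$ with at least one vertex.

Let $V_i$ be the Cartesian product of the sets $V(G_\tau)$ over all terms $\tau$ whose repeated variable is $x_i$. If there are no such terms, $V_i$ is a single point. We define an $r$-graph $G$ on the disjoint union of the $V_i$. For a term of the first form, take all $r$-sets with one vertex in each of $V_{j_1}, \ldots, V_{j_r}$. For a term $\tau$ of the second form, take all $r$-sets with one vertex in each of $V_{j_1}, \ldots, V_{j_{r-s}}$, and with $s$ vertices in $V_i$ which project bijectively onto an edge of $G_\tau$.

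Consider a weighting of $G$ which gives each $V_i$ total weight $x_i$. The edges of a term of the first form contribute exactly that term to $p_G$. The edges of a term $\tau$ of the second form contribute $p_{G_\tau}(\nu)\frac{r!}{s!}x_i^sx_{j_1} \cdots x_{j_{r-s}}$, where $\nu$ is the normalised projection to $V(G_\tau)$ of the weights on $V_i$. Hence $p_G \leq Q(\mathbf{x})$. Equality holds when the weights on each $V_i$ are proportional to a product of optimal vectors. Thus $\lambda(Q) = \lambda(G) \in \PI{r}$.
\end{proof}

One special case will appear repeatedly. For $0 \leq x,y < d$ let $\Phi_d(x,y)$ be the maximum over $\beta \in [0,1]$ of
\begin{equation}
\label{eq:twopart}
x(1-\beta)^3 + 3d\beta(1-\beta)^2 + y\beta^3.
\end{equation}
If $x,y \in \PI{3}$ and $d \in \PI{2}$, then $\Phi_d(x,y) \in \PI{3}$ by the Substitution Principle. With $\theta = \beta/(1-\beta)$, the derivative of \eqref{eq:twopart} with respect to $\beta$ is
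\begin{equation}
\label{eq:derivative}
3(1-\beta)^2(y\theta^2 - 2d\theta + d - x).
\end{equation}
An interior maximum can only occur at the smallest root in $\theta$, and so
\begin{equation}
\label{eq:Phi}
\Phi_d(x,y) = \max\left\{y, \frac{d+y\theta^2}{(1+\theta)^2}\right\}, \quad \textrm{where } \theta = \frac{d-x}{d+\sqrt{d^2-y(d-x)}}.
\end{equation}
In particular,
\begin{equation*}
T_d(x) := \Phi_d(x,0) = \frac{4d^3}{(3d-x)^2}.
\end{equation*}

\section{\normalsize An interval of densities for $3$-graphs}

The aim of this section is the following statement.

\begin{proposition}
\label{prop:seed}
$[32/81,\, 0.41] \subseteq \PI{3}$.
\end{proposition}

\subsection{\normalsize The digits}

For a finite set of reals, its \textit{range} is the difference between its largest and smallest elements. Its \textit{step} is the largest difference between consecutive elements.

\begin{lemma}
\label{lem:digits}
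There is a finite set $D \subseteq \PI{3}$ containing $0, \frac{2}{9}, \frac{1}{4}, \frac{5}{18}, \frac{10}{27}, \frac{3}{8}$ and $\frac{32}{81}$, such that $D \cap [\frac{5}{18}, \frac{32}{81}]$ has step at most $\frac{2}{189}$.
\end{lemma}
\begin{proof}
The numbers $T_{1-1/k}(0) = \frac{4(k-1)}{9k}$ lie in $\PI{3}$. For $2 \leq k \leq 9$ they are $\frac{2}{9}, \frac{8}{27}, \frac{1}{3}, \frac{16}{45}, \frac{10}{27}, \frac{8}{21}, \frac{7}{18}, \frac{32}{81}$. Also $\frac{3}{8} = T_{2/3}(\frac{2}{9}) \in \PI{3}$.

It is well known that $\frac{1}{4} \in \PI{3}$. To see this, let $y \in \PI{3}$ with $y \leq \frac14$. Then $y' := \lambda(6abc + y(a^3+b^3+c^3)) \in \PI{3}$. Moreover $\frac{2}{9}+\frac{y}{9} \leq y' \leq \frac{1}{4}$, because $a^3+b^3+c^3+24abc \leq (a+b+c)^3$. Iterating from $y=0$ gives a sequence converging to $\frac{1}{4}$.

Write $T = T_{1/2}$ and $\Phi = \Phi_{1/2}$. Let $D$ consist of $0, \frac{2}{9}, \frac{1}{4}$ and the numbers below, which increase down the columns. The values are rounded.
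\begin{equation*}
\renewcommand{\arraystretch}{1.25}
\begin{array}{ll|ll|ll}
5/18 & 0.27778 & \Phi(\frac14,\frac{8}{25}) & 0.32285 & T(\frac13) & 0.36735\\
\pi(K_4^-) & \textrm{in } [\frac27, 0.2871] & 1/3 & 0.33333 & 10/27 & 0.37037\\
8/27 & 0.29630 & T(\frac{5}{18}) & 0.33471 & 3/8 & 0.37500\\
T(\frac29) & 0.30624 & T(\frac{8}{27}) & 0.34509 & 8/21 & 0.38095\\
\Phi(\frac29,\frac{8}{27}) & 0.30963 & 16/45 & 0.35556 & 7/18 & 0.38889\\
T(\frac14)=\frac{8}{25} & 0.32000 & T(\frac{8}{25}) & 0.35909 & 32/81 & 0.39506
\end{array}
\end{equation*}
They all belong to $\PI{3}$, by Theorem~\ref{thm:known} and Section 3. We have $\frac{8}{27} - \pi(K_4^-) \leq \frac{8}{27}-\frac{2}{7} = \frac{2}{189}$. Every other difference of consecutive entries is less than $0.0105 < \frac{2}{189}$.
\end{proof}

\subsection{\normalsize The Carry Lemma}

Let $Q_0$ be a polynomial, $M_1, \ldots, M_N$ monomials, and $D_1, \ldots, D_N$ finite sets of reals, where $D_s$ has range $R_s$ and step at most $g_s$. For $\omega \in D_1 \times \cdots \times D_N$ put
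\begin{equation*}
Q_\omega := Q_0 + \sum_{s=1}^N \omega_s M_s.
\end{equation*}
We write $Q_{\min}$ and $Q_{\max}$ for the polynomials in which all digits $\omega_s$ are smallest, respectively largest.

\begin{lemma}[The Carry Lemma]
Let $\eps > 0$ and $\lambda(Q_{\min}) \leq \alpha < \lambda(Q_{\max})$. Suppose that whenever $\lambda(Q_\omega) > \alpha$, every optimal vector $\mathbf{x}$ of $Q_\omega$ satisfies
\begin{equation}
\label{eq:carry}
g_s M_s(\mathbf{x}) \leq \eps + \sum_{t<s} R_t M_t(\mathbf{x}) \qquad \textrm{for all } s.
\end{equation}
Then $\alpha < \lambda(Q_\omega) \leq \alpha+\eps$ for some $\omega$.
\end{lemma}
\begin{proof}
Order the vectors $\omega$ lexicographically, with the last digit the most significant. Take the first $\omega$ with $\lambda(Q_\omega) > \alpha$, and let $\mathbf{x}$ be optimal for it. Some digit of $\omega$ is not smallest possible. Let $s$ be the least index of such a digit. The predecessor $\omega'$ of $\omega$ is obtained by lowering $\omega_s$ to the previous element of $D_s$ and raising $\omega_t$ by $R_t$ for every $t<s$. By \eqref{eq:carry},
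\begin{equation*}
\lambda(Q_\omega) = Q_\omega(\mathbf{x}) \leq Q_{\omega'}(\mathbf{x}) + \eps \leq \alpha+\eps. \qedhere
\end{equation*}
\end{proof}

\subsection{\normalsize The Chain Lemma}

For non-negative $x_0, \ldots, x_n$ we write $X_j := x_j + \cdots + x_n$ and
\begin{equation*}
C(x_0, \ldots, x_n) := 6\sum_{j=0}^{n-2} x_jx_{j+1}X_{j+2}.
\end{equation*}
This is the polynomial of the $3$-graph with edges $\{j,j+1,l\}$, $l \geq j+2$, which we call the \textit{chain}. We use the letter $C$ for vectors of any length.

\begin{lemma}
\label{lem:chainbound}
$C(x_0, \ldots, x_n) + \frac{3}{8}\sum_{j=0}^n x_j^3 \leq \frac{3}{8}X_0^3$.
\end{lemma}
\begin{proof}
The function $2+t+1/t+\sqrt{1+t}$ is at least $4+\frac43$ for $t \geq \frac79$, and it decreases on $(0,\frac79]$. So it is at least $\frac{16}{3}$ for all $t>0$. Using the AM--GM inequality and then $t = b/c$, we get for $a,b,c \geq 0$ that
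\begin{equation*}
a(b+c)^2 + \frac{a^2(b+c)}{2} + \frac{b^2c}{2} \geq a(b+c)^2 + ab\sqrt{c(b+c)} \geq \frac{16}{3}abc.
\end{equation*}
Summing over $(a,b,c) = (x_j,x_{j+1},X_{j+2})$ gives
\begin{equation*}
\frac{8}{9}C(x_0, \ldots, x_n) \leq \sum_{j=0}^{n-1} (x_jX_{j+1}^2 + x_j^2X_{j+1}) = \frac{1}{3}\Big(X_0^3 - \sum_{j=0}^n x_j^3\Big). \qedhere
\end{equation*}
\end{proof}

The next lemma says that a heavy first vertex controls the weights along the whole chain.

\begin{lemma}[The Chain Lemma]
Let $n \geq 3$ and $\xi_1, \ldots, \xi_n \in [\frac{5}{18},\frac{3}{8}]$. Let $x_0, \ldots, x_n \geq 0$ satisfy $x_0 \geq \frac{9}{11}X_1 > 0$. Suppose that this vector maximises
\begin{equation}
\label{eq:chainobj}
C(x_0, \ldots, x_n) + \sum_{j=1}^n \xi_jx_j^3
\end{equation}
among the non-negative vectors with the same $x_0$ and $X_1$. Then
\begin{enumerate}
\item[(i)] $0.45X_j \leq x_j \leq 0.6X_j$ for $1 \leq j \leq n-1$;
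\item[(ii)] $x_j \leq X_{j+1}$ for $1 \leq j \leq n-2$;
\item[(iii)] $\sum_{i \geq j} x_i^3 \geq \frac{16}{147}X_j^3$ for $1 \leq j \leq n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $1 \leq j \leq n-1$ and assume that $x_{j-1} \geq \frac{9}{11}X_j > 0$. Write $(x_{j+1}, \ldots, x_n) = X_{j+1}\mathbf{w}$, where $\mathbf{w} = (w_{j+1}, \ldots, w_n)$ is non-negative with sum $1$. Replace $x_j$ by $tX_j$ and $(x_{j+1}, \ldots, x_n)$ by $(1-t)X_j\mathbf{w}$. Up to a constant, \eqref{eq:chainobj} becomes $X_j^3\varphi(t)$, where
\begin{equation*}
\varphi(t) = ht(1-t) + \xi_jt^3 + \gamma t(1-t)^2 + U(1-t)^3.
\end{equation*}
Here $h = 6x_{j-1}/X_j > 4.9$ and $\gamma = 6w_{j+1}(1-w_{j+1}) \in [0,\frac32]$. Further, $U = C(\mathbf{w}) + \sum_{i>j}\xi_iw_i^3 \in [0,\frac38]$ by Lemma~\ref{lem:chainbound}. The point $x_j/X_j$ maximises $\varphi$ on $[0,1]$, and
\begin{equation*}
\varphi'(t) = h(1-2t) + 3\xi_jt^2 + \gamma(1-t)(1-3t) - 3U(1-t)^2.
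\end{equation*}

For $t \leq \frac13$ we have $\varphi'(t) \geq \frac{4.9}{3} - \frac98 > 0$. For $\frac13 \leq t \leq 0.45$ we have
\begin{align*}
\varphi'(t) &\geq 4.9(1-2t) + \tfrac56t^2 - \tfrac32(1-t)(3t-1) - \tfrac98(1-t)^2\\
&\geq 5.275 - 13.55t + 4.2t^2 \geq 0.028.
\end{align*}
For $t \geq \frac12$ we have
\begin{equation}
\label{eq:upperder}
\varphi'(t) \leq -4.9(2t-1) + \tfrac98t^2 - \gamma(1-t)(3t-1).
\end{equation}
The right-hand side is convex in $t$ and negative at $0.6$ and at $1$. Hence $0.45 \leq x_j/X_j \leq 0.6$. This implies $x_j \geq \frac{9}{11}X_{j+1} > 0$, so (i) follows by induction on $j$.

If $j \leq n-2$, then (i) for $j+1$ gives $\gamma \geq 1.44$. The right-hand side of \eqref{eq:upperder} is then negative at $\frac12$ too. So $x_j/X_j \leq \frac12$, which is (ii).

Statement (iii) is clear for $j=n$. For smaller $j$ it follows by downward induction from (i) and the inequality $t^3 + \frac{16}{147}(1-t)^3 \geq \frac{16}{147}$ for $0.45 \leq t \leq 1$. This inequality holds because $t^2/(3-3t+t^2)$ increases on $[0,1]$ and exceeds $0.109 > \frac{16}{147}$ at $0.45$.
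\end{proof}

\subsection{\normalsize The Balancing Lemma}

We can now describe the construction. Let $k \in \{7,8\}$, $m := \lfloor k/2 \rfloor - 1$ and $n \geq 3$. The variables are $b, a_1, \ldots, a_{k-1}, x_1, \ldots, x_n$, and we use the abbreviations
\begin{equation*}
a_0 := x_1 + \cdots + x_n, \qquad x_0 := a_1.
\end{equation*}
Define
\begin{align*}
Q :=\ & 6b\sum_{0 \leq i < j \leq k-1} a_ia_j + C(x_0, \ldots, x_n)\\
&+ \sum_{j=1}^n \xi_jx_j^3 + \sum_{i=1}^{k-1}\eta_ia_i^3 + \zeta b^3 + \sum_{i=1}^m \gamma_ia_{2i}^2a_{2i+1}.
\end{align*}
So the link of the part $b$ is a complete $k$-partite graph. The chain starts in one of its classes and continues inside another. The coefficients in the second line are the digits. We list them from the least to the most significant, with $D$ given by Lemma~\ref{lem:digits}.
\begin{equation*}
\renewcommand{\arraystretch}{1.3}
\begin{array}{l|l|c|c}
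\textrm{digits} & \textrm{allowed values} & \textrm{range} & \textrm{step at most}\\ \hline
\xi_n, \xi_{n-1}, \ldots, \xi_1 & D \cap [\frac{5}{18},\frac38] & 7/72 & 2/189\\
\eta_1 & D \cap [\frac{5}{18},\frac{10}{27}] & 5/54 & 2/189\\
\eta_2, \eta_3, \eta_4 & D \cap [\frac29,\frac{10}{27}] & 4/27 & 1/36\\
\eta_5, \ldots, \eta_{k-1} & D \cap [0,\frac{10}{27}] & 10/27 & 2/9\\
\zeta & D \cap [\frac{5}{18},\frac{32}{81}] & 19/162 & 2/189\\
\gamma_1, \ldots, \gamma_m & \{0,\frac32\} & 3/2 & 3/2
\end{array}
\end{equation*}
After expansion, $Q$ is a sum of $3$-admissible terms with different monomials. Hence $\lambda(Q) \in \PI{3}$ for every choice of digits.

It is convenient to write a point of the simplex as
\begin{equation*}
b = \beta, \qquad (a_0, \ldots, a_{k-1}) = (1-\beta)\mathbf{z}, \qquad (x_1, \ldots, x_n) = a_0\mathbf{w},
\end{equation*}
where $\beta \in [0,1]$, $\mathbf{z} = (z_0, \ldots, z_{k-1}) \in \Delta_k$ and $\mathbf{w} = (w_1, \ldots, w_n) \in \Delta_n$ vary independently. Put
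\begin{equation*}
\gamma_0 := 6w_1(1-w_1) \leq \tfrac32, \qquad \eta_0 := C(\mathbf{w}) + \sum_{j=1}^n\xi_jw_j^3 \leq \tfrac38,
\end{equation*}
the last bound being Lemma~\ref{lem:chainbound}. Then
\begin{equation}
\label{eq:reduced}
Q = H(1-\beta)^3 + 3(1-S)\beta(1-\beta)^2 + \zeta\beta^3,
\end{equation}
where
\begin{equation*}
S := \sum_{i=0}^{k-1} z_i^2, \qquad H := \sum_{i=0}^{k-1}\eta_iz_i^3 + \sum_{i=0}^m \gamma_iz_{2i}^2z_{2i+1}.
\end{equation*}
Finally, set $\theta := \beta/(1-\beta)$ and $\mu := \max_i z_i$.

\begin{lemma}[The Balancing Lemma]
Suppose that $\lambda(Q) > 32/81$. Then every optimal vector of $Q$ has the following properties.
\begin{enumerate}
\item[(A)] $0.5 < \theta < 0.59$.
\item[(B)] $\mu \leq \frac{2}{11}$, and $z_i \geq \frac34\mu$ for all $i$. If $k=8$, then $\mu < 0.154$.
\item[(C)] $\frac{9}{11}z_0 \leq z_1 \leq z_0$, and the Chain Lemma applies to $x_0, \ldots, x_n$.
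\end{enumerate}
\end{lemma}
\begin{proof}
Fix an optimal vector and write $c := 32/81$.

\begin{claim}
\label{clm:H}
$H \leq 0.393$ and $H \leq 0.9\,S^{3/2}$.
\end{claim}
\begin{proof}
Split $H$ into blocks, one for each pair $(q,p) = (z_{2i},z_{2i+1})$ with $0 \leq i \leq m$. For $k=7$ there is one more block, with $(q,p) = (z_6,0)$. It is enough to bound each block by $0.393(p+q)^3$ and by $0.9(p^2+q^2)^{3/2}$.

The block $i=0$ is at most $\frac38(p+q)^3$, by Lemma~\ref{lem:chainbound} applied to the vector $(z_1,z_0\mathbf{w})$. Any other block is at most $\frac{10}{27}(p^3+q^3)+\frac32pq^2$. Subtracting this from $0.393(p+q)^3$ leaves at least
\begin{equation*}
q(0.0226q^2 - 0.321pq + 1.179p^2),
\end{equation*}
which is non-negative as $0.321^2 < 4 \cdot 0.0226 \cdot 1.179$.

For the second bound, every block is at most $\frac38(p^3+4pq^2+q^3)$. By homogeneity we may take $p^2+q^2=1$. Then $q^3 \leq 1-p^2$, so
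\begin{equation*}
p^3+4pq^2+q^3 \leq 1+4p-p^2-3p^3.
\end{equation*}
The right-hand side is largest at $p = (\sqrt{37}-1)/9$, where it equals $2.3996\ldots < 2.4$.
\end{proof}

As $H < c$ and $\zeta \leq c$, it follows from \eqref{eq:reduced} that $0<\beta<1$.

\begin{claim}
\label{clm:S}
$S < 0.2$.
\end{claim}
\begin{proof}
By \eqref{eq:reduced} we have $H + 3(1-S)\theta + \zeta\theta^3 > c(1+\theta)^3$. As $\zeta \leq c$, this gives $H + 3(1-c-S)\theta - 3c\theta^2 > c$. Maximise the left-hand side over $\theta \geq 0$, and use $\frac{3}{4c} < 1.9$ and $c > 0.395$. We obtain
\begin{equation*}
H + 1.9\max\{0.605-S,0\}^2 > 0.395.
\end{equation*}
If $S \geq 0.575$, this contradicts $H \leq 0.393$. If $0.2 \leq S \leq 0.575$, the left-hand side is at most $0.9S^{3/2} + 1.9(0.605-S)^2$. This function is convex, and it is less than $0.3922$ and $0.3942$ at the two endpoints. So this case is impossible as well.
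\end{proof}

We now prove (A) and (B). The two claims give $H < 0.0805$. By \eqref{eq:derivative} and \eqref{eq:reduced}, $\theta$ is the smaller root of
\begin{equation*}
f(t) := \zeta t^2 + (1-S)(1-2t) - H.
\end{equation*}
We have $f(0.49) > 0.0666+0.016-0.0805 > 0$ and $f(0.59) < 0.138-0.144 < 0$. Thus $0.49 < \theta < 0.59$.

For fixed $\beta$ and $\mathbf{w}$, the vector $\mathbf{z}$ maximises $H - 3\theta S$ on $\Delta_k$. Moving weight from $z_j$ to $z_i$ shows that
\begin{equation}
\label{eq:move}
6\theta(z_j-z_i) \leq \partial_jH - \partial_iH \qquad \textrm{whenever } z_j > 0.
\end{equation}
All partial derivatives of $H$ lie in $[0,\frac{33}{8}\mu^2]$. Therefore
\begin{equation}
\label{eq:spread}
\mu - z_i \leq \frac{11}{16\theta}\mu^2 \qquad \textrm{for all } i.
\end{equation}
Sum this over seven indices, one of which has $z_i = \mu$ and contributes nothing. This gives
\begin{equation}
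\label{eq:mu}
7\mu - 1 \leq \frac{33}{8\theta}\mu^2.
\end{equation}
As $\theta > 0.49$, we get $7\mu-1 \leq 8.5\mu^2$, which fails on $[0.19,0.45]$. Since $\mu \leq \sqrt{S} < 0.45$, we conclude that $\mu < 0.19$.

For $p,q \leq \mu$ we have $pq^2 \leq \mu^2(p+q)/2$. Hence $H \leq (\frac38+\frac34)\mu^2 < 0.041 < \zeta/4$. So $f(0.5) > 0$, which proves (A).

With $\theta > 0.5$, inequality \eqref{eq:mu} gives $(11\mu-2)(3\mu-2) \geq 0$, so $\mu \leq \frac{2}{11}$. Then \eqref{eq:spread} gives $\mu - z_i \leq \frac{11}{8}\mu^2 \leq \frac{\mu}{4}$. If $k=8$, summing over all indices gives $8\mu-1 \leq \frac{77}{8}\mu^2$, which fails on $[0.154,\frac{2}{11}]$. This proves (B).

For (C), note that all $z_i$ are positive and that
\begin{equation*}
\partial_0H - \partial_1H = 3\eta_0z_0^2 - 3\eta_1z_1^2 + \gamma_0z_0(2z_1-z_0).
\end{equation*}
If $z_1 \leq z_0$, then \eqref{eq:move} yields $3(z_0-z_1) \leq (\frac98+\frac32)z_0^2$, so $z_0 - z_1 \leq z_0^2 \leq \frac{2}{11}z_0$. Thus in every case $z_1 \geq \frac{9}{11}z_0$, that is, $x_0 \geq \frac{9}{11}X_1 > 0$. Changing $x_1, \ldots, x_n$ while keeping their sum affects only the part \eqref{eq:chainobj} of $Q$. So the Chain Lemma applies, and in particular $\gamma_0 \geq 1.44 > \frac{10}{9}$. If $z_1 > z_0$, then \eqref{eq:move} would give
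\begin{equation*}
3(z_1-z_0) \leq \tfrac{10}{9}z_1^2 - \gamma_0z_0z_1 \leq \tfrac{10}{9}z_1(z_1-z_0),
\end{equation*}
which is absurd. This proves (C).
\end{proof}

\subsection{\normalsize End of the proof}

It remains to check the hypotheses of the Carry Lemma.

\begin{lemma}
\label{lem:carries}
If $\lambda(Q) > 32/81$, then every optimal vector of $Q$ satisfies \eqref{eq:carry} with $\eps = 0.55^{n-2}$.
\end{lemma}
\begin{proof}
We go through the digits in order, using (i)--(iii) of the Chain Lemma and (A)--(C) of the Balancing Lemma.

By (i), $X_{n-1} \leq 0.55^{n-2}$, which settles $\xi_n$ and $\xi_{n-1}$. For $\xi_j$ with $j \leq n-2$, we use (ii), (iii) and the identity $\frac{2}{189} = \frac{7}{72}\cdot\frac{16}{147}$ to get
\begin{equation*}
\frac{2}{189}x_j^3 \leq \frac{2}{189}X_{j+1}^3 \leq \frac{7}{72}\sum_{i>j}x_i^3.
\end{equation*}
By (C) we have $a_1 = x_0 \leq X_1$. So the same inequality holds for $j=0$, and this settles $\eta_1$.

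By (B), $a_j^3 \geq \frac{27}{64}a_i^3$ for all $i,j$. The digits $\eta_2,\eta_3,\eta_4$ are therefore covered by $\eta_1$ alone, since $\frac{1}{36} < \frac{5}{54}\cdot\frac{27}{64}$. The digits $\eta_i$ with $i \geq 5$ are covered by $\eta_1, \ldots, \eta_4$, since
\begin{equation*}
\frac29 < \frac{29}{128} = \Big(\frac{5}{54} + 3\cdot\frac{4}{27}\Big)\frac{27}{64}.
\end{equation*}

Next consider $\zeta$. We divide all monomials by $(1-\beta)^3$, so that $b^3$ becomes $\theta^3$ and $a_i^3$ becomes $z_i^3$. Let $\rho_i$ be the range of $\eta_i$. By H\"older's inequality,
\begin{equation*}
\sum_{i=1}^{k-1}\rho_iz_i^3 \geq (1-z_0)^3\Big(\sum_{i=1}^{k-1}\rho_i^{-1/2}\Big)^{-2}.
\end{equation*}
By (B), the right-hand side is at least $(9/11)^3/14.37^2$ for $k=7$, and at least $0.846^3/16.02^2$ for $k=8$. Both numbers exceed $0.0023$. On the other hand, $\frac{2}{189}\theta^3 < 0.0022$ by (A).

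Finally, each of $\gamma_1, \ldots, \gamma_m$ is covered by $\zeta$, because $\frac32\mu^3 < 0.01 < \frac{19}{162}\theta^3$.
\end{proof}

\begin{lemma}
\label{lem:ends}
For $k=7$ we have $\lambda(Q_{\min}) \leq 32/81$ and $\lambda(Q_{\max}) > 0.402$. For $k=8$ we have $\lambda(Q_{\min}) \leq 0.402$ and $\lambda(Q_{\max}) > 0.41$.
\end{lemma}
\begin{proof}
For $Q_{\max}$ take $\beta = 0.36$, all $z_i = 1/k$, and $\mathbf{w} = (\frac12,\frac14,\frac14,0,\ldots,0)$. Then $\gamma_0 = \frac32$ and $\eta_0 > 0.24$, so
\begin{equation*}
k^3H > \tfrac32\lfloor k/2 \rfloor + 0.24 + \tfrac{10}{27}(k-1).
\end{equation*}
This exceeds $6.96$ for $k=7$ and $8.83$ for $k=8$. By \eqref{eq:reduced}, the value of $Q_{\max}$ exceeds $0.4029$ and $0.41002$ respectively.

Now consider $Q_{\min}$. We may assume that $\lambda(Q_{\min}) > 32/81$, so that the Balancing Lemma applies to an optimal vector. We have $H \leq H^*(\mathbf{z})$, where
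\begin{equation*}
H^*(\mathbf{z}) := \tfrac32z_0^2z_1 + \tfrac38z_0^3 + \tfrac{5}{18}z_1^3 + \tfrac29(z_2^3+z_3^3+z_4^3).
\end{equation*}
Let $\mathbf{u} = (\frac1k, \ldots, \frac1k)$ and $\delta = \|\mathbf{z}-\mathbf{u}\|_2$, so that $S = \frac1k+\delta^2$. Then $H^*(\mathbf{u}) < 2.82/k^3$ and
\begin{equation*}
k^2\,\nabla H^*(\mathbf{u}) = (\tfrac{33}{8}, \tfrac73, \tfrac23, \tfrac23, \tfrac23, 0, \ldots, 0).
\end{equation*}
Subtracting $1$ from each coordinate does not change the inner product of this vector with $\mathbf{z}-\mathbf{u}$, and it leaves a vector of squared norm less than $k+7 \leq 2k$. On $[0,\frac{2}{11}]^k$ the Hessian of $H^*$ has non-negative entries and row sums at most $\frac{33}{4}\cdot\frac{2}{11} = \frac32$, so its norm is at most $\frac32$. By Taylor's theorem and $\theta > \frac12$,
\begin{equation*}
H - 3\theta\delta^2 \leq \frac{2.82}{k^3} + \frac{\sqrt{2k}}{k^2}\delta + \frac34\delta^2 - \frac32\delta^2 \leq \frac{2.82}{k^3} + \frac{2}{3k^3} < \frac{3.5}{k^3}.
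\end{equation*}
Substituting in \eqref{eq:reduced} gives
\begin{equation*}
\lambda(Q_{\min}) \leq \Phi_{1-1/k}\Big(\frac{3.5}{k^3}, \frac{5}{18}\Big).
\end{equation*}
By \eqref{eq:Phi}, this is $0.39496\ldots < 32/81$ for $k=7$, and $0.40196\ldots < 0.402$ for $k=8$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:seed}]
Let $\alpha \in [32/81, 0.41]$. Take $k=7$ if $\alpha \leq 0.402$ and $k=8$ otherwise. By Lemmas~\ref{lem:carries} and~\ref{lem:ends}, the Carry Lemma applies for every $n \geq 3$. It gives an element of $\PI{3}$ in $(\alpha, \alpha+0.55^{n-2}]$. As $\PI{3}$ is closed, it contains $\alpha$.
\end{proof}

\section{\normalsize Larger densities and larger uniformities}

We now spread the interval of Proposition~\ref{prop:seed}. The maps used here generalise the lifting of Peng \cite{Peng} and the map $\mathfrak{j}$ of Grosu \cite{Grosu}, which for $r=3$ is $T_1$.

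\begin{proof}[Proof of Theorem \ref{thm:interval}]
Put $c_r := \frac{16}{9}\cdot\frac{r!}{r^r}$, so that $c_3 = 32/81$. We use induction on $r$.

Let $r=3$ and $d \in \{\frac12,\frac23,1\}$. The map $T_d$ is continuous and increasing on $[0,d)$, and it sends $\PI{3} \cap [0,d)$ into itself. Also $T_d(x) > x$ on $[0,d)$, because
\begin{equation*}
4d^3 - x(3d-x)^2 = (d-x)^2(4d-x).
\end{equation*}
So the iterated images of $[c_3,T_d(c_3)]$ cover $[c_3,d)$. Hence if $\PI{3}$ contains $[c_3,T_d(c_3)]$, then it contains $[c_3,d]$. Now
\begin{equation*}
T_{1/2}(c_3) = 0.4095\ldots, \qquad T_{2/3}(c_3) = 0.4601\ldots, \qquad T_1(c_3) = 0.5894\ldots.
\end{equation*}
Starting from Proposition~\ref{prop:seed}, we obtain in turn $[c_3,\frac12]$, $[c_3,\frac23]$ and $[c_3,1]$.

Let $r \geq 4$ and assume that $[c_{r-1},1] \subseteq \PI{r-1}$. Define the continuous function
\begin{equation*}
\Psi(x,d) := \max_{0 \leq \beta \leq 1}\big(x(1-\beta)^r + dr\beta(1-\beta)^{r-1}\big).
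\end{equation*}
By the Substitution Principle, $\Psi(x,d) \in \PI{r}$ whenever $x \in \PI{r}$ and $d \in [c_{r-1},1]$.

We have $\Psi(0,d) = \sigma d$, where $\sigma := (1-1/r)^{r-1}$, and $\sigma c_{r-1} = c_r$. So $[c_r,\sigma] \subseteq \PI{r}$. Moreover $\sigma > c_{r-1}$. For $r=4$ this says $\frac{27}{64} > \frac{32}{81}$, and for $r \geq 5$ we have $\sigma > \frac1e > \frac16 \geq c_{r-1}$.

Let $s$ be the largest number with $[c_r,s] \subseteq \PI{r}$, and suppose that $s<1$. Since $s > c_{r-1}$, all the values $\Psi(s,d)$ with $s \leq d \leq 1$ lie in $\PI{r}$. By the binomial theorem, $\Psi(s,s) = s$. On the other hand $\Psi(s,1) > s$, because the derivative at $\beta=0$ is $r(1-s) > 0$. By the intermediate value theorem this contradicts the choice of $s$. Thus $s=1$.
\end{proof}

\section{\normalsize Open problems}

\subsection{\normalsize The last gap}

Let $c^*$ be the least number with $[c^*,1] \subseteq \PI{3}$. We now know that $8/27 \leq c^* \leq 32/81$.

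\begin{problem}
Determine $c^*$. In particular, is $c^* = 8/27$?
\end{problem}

We do not expect $32/81$ to be the answer. However, our argument as it stands cannot go below $3/8$, since the chain uses digits of that size. The question of Erd\H os whether $2/9$ is a jump lies further out of reach, because the chain contains $K_4^-$, whose Lagrangian is $8/27$.

\subsection{\normalsize Finite families}

Grosu proved that the densities of finite families of $r$-graphs are closed under $\oplus_r$. Our proof of Theorem~\ref{thm:semiring} passes to a limit, and so it gives no control over the size of the forbidden family.

\begin{problem}
For fixed $r \geq 3$, is the set of Tur\'an densities of finite families of $r$-graphs closed under $\otimes$?
\end{problem}

\begin{thebibliography}{99}

\bibitem{BT} R.~Baber and J.~Talbot. Hypergraphs do jump. \textit{Combin. Probab. Comput.}, 20:161--171, 2011.

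\bibitem{BS} W.~G. Brown and M.~Simonovits. Digraph extremal problems, hypergraph extremal problems, and the densities of graph structures. \textit{Discrete Math.}, 48:147--162, 1984.

\bibitem{Erdos} P.~Erd\H os. On extremal problems of graphs and generalized graphs. \textit{Israel J. Math.}, 2:183--190, 1964.

\bibitem{FRV} V.~Falgas-Ravry and E.~R. Vaughan. Applications of the semi-definite method to the Tur\'an density problem for 3-graphs. \textit{Combin. Probab. Comput.}, 22:21--54, 2013.

\bibitem{FF} P.~Frankl and Z.~F\"uredi. An exact result for 3-graphs. \textit{Discrete Math.}, 50:323--328, 1984.

\bibitem{FPRT} P.~Frankl, Y.~Peng, V.~R\"odl, and J.~Talbot. A note on the jumping constant conjecture of Erd\H os. \textit{J. Combin. Theory Ser. B}, 97:204--216, 2007.

\bibitem{FR} P.~Frankl and V.~R\"odl. Hypergraphs do not jump. \textit{Combinatorica}, 4:149--159, 1984.

\bibitem{GS} B.~Gillott and B.~R. Shaw. A note on hypergraph non-jumps. arXiv:2612.05804, 2026.

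\bibitem{Grosu} C.~Grosu. On the algebraic and topological structure of the set of Tur\'an densities. \textit{J. Combin. Theory Ser. B}, 118:137--185, 2016.

\bibitem{Hall} M.~Hall, Jr. On the sum and product of continued fractions. \textit{Ann. of Math.}, 48:966--993, 1947.

\bibitem{LL} H.~Li and X.~Liu. On the structure of uniform Tur\'an densities. arXiv:2610.07049, 2026.

\bibitem{LLM} H.~Li, X.~Liu, and D.~Mubayi. The complete structure of possible Tur\'an densities in large uniformities. Preprint, as cited in \cite{LL}.

\bibitem{LM} X.~Liu and D.~Mubayi. The number $4/9$ is a non-jump for $3$-graphs. arXiv:2605.13567, 2026.

\bibitem{LP} X.~Liu and O.~Pikhurko. Intervals of hypergraph Tur\'an densities. arXiv:2605.25914, 2026.

\bibitem{Peng} Y.~Peng. On jumping densities of hypergraphs. \textit{Graphs Combin.}, 25:759--766, 2009.

\bibitem{Pikhurko} O.~Pikhurko. On possible Tur\'an densities. \textit{Israel J. Math.}, 201:415--454, 2014.

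\bibitem{Shaw} B.~R. Shaw. Minimal hypergraph non-jumps. \textit{European J. Combin.}, 137:104400, 2026.

\bibitem{YP} Z.~Yan and Y.~Peng. Non-jumping Tur\'an densities of hypergraphs. \textit{Discrete Math.}, 346:113195, 2023.

\end{thebibliography}

\end{document}
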